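\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{step}{Step}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mo}{{\sf M}}
\newcommand{\No}{{\sf N}}
\newcommand{\Spl}{{\sf Spl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\ph}{\mathbf{\Phi}}
\newcommand{\RR}{\mathbf{R}}
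\newcommand{\D}{\mathbf{D^b}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}

\title[Kodaira dimension of moduli of bundles on Fano threefolds]{The Kodaira dimension of moduli spaces of \\ vector bundles on prime Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Prime Fano threefolds. Moduli of instanton bundles. Varieties of general type. Del Pezzo fibrations. Brill-Noether loci.}
\subjclass[2020]{Primary 14J60. Secondary 14D20, 14J45, 14E08, 14H60.}

\begin{abstract}
Let $X$ be a general prime Fano threefold of genus $g$. We study the component $\Mo(d)$, of dimension $2d-g-2$, which Brambilla and Faenzi constructed in the moduli space of rank $2$ stable sheaves on $X$ with $c_1=1$, $c_2=d$.

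We prove that, as soon as its dimension is at least $5$, the variety $\Mo(d)$ is of general type if $3\le g\le 7$, and is not uniruled if $g=8$. The same holds for the general fibres of its Abel-Jacobi map.

In genus $7$, where $X$ is rational, $\Mo(d)$ is of general type for all $d\geq 5$. This gives Brill-Noether components of general type, in every rank, on a general curve of genus $7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex Fano threefold of Picard number one. The notion of instanton bundle was extended from $\p^3$ to $X$ in \cite{Fa} and \cite{Ku2}. The basic problems about the moduli spaces of these bundles are the same as on $\p^3$: one asks whether they are smooth, whether they are irreducible, and how far they are from being rational. This paper is about the last problem.

The answer is known in several cases where $c_2$ is small. On a cubic threefold, which has index $2$, the space of instantons with $c_2=2$ is birational to the intermediate Jacobian $J(X)$, see \cite{Dr}. In index $1$, the threefold $X$ is called prime, and its genus $g$ is given by $-K_X^3=2g-2$. For $g=8$, the moduli space $\Mo_X(2,1,6)$ is the Fano surface of a cubic threefold, see \cite{IM}. For $g=7$, the space $\Mo_X(2,1,5)$ is a curve $\Gamma$ of genus $7$, and $\Mo_X(2,1,6)$ is the Brill-Noether locus $W^1_6(\Gamma)$, see \cite{IMa}, \cite{BF1}.

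For all $d\ge g/2+1$, Brambilla and Faenzi constructed in \cite{BF1} a generically smooth component $\Mo(d)$ of $\Mo_X(2,1,d)$, of dimension $2d-g-2$, whose general point is an instanton bundle. In genus $7$ they showed that it is birational to a component of a Brill-Noether locus of bundles of rank $d-5$ on $\Gamma$. To our knowledge, the Kodaira dimension of $\Mo(d)$ for large $d$ was not known in any genus.

In the examples above, the moduli space is governed by its Abel-Jacobi map to $J(X)$. When $d$ grows the fibres of this map become large, and one might expect them to be rationally connected. This is what happens for moduli spaces of stable objects in the Kuznetsov component of a cubic threefold, where the general fibres are Fano varieties, see \cite{LLPZ}. One might also expect the moduli space to reflect the Kodaira dimension of the underlying variety, as in J. Li's theorem \cite{Li} on surfaces of general type. We show that both expectations fail.

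\begin{thm*}
Let $X$ be a general prime Fano threefold of genus $g$, and assume $2d-g-2\ge 5$. If $3\le g\le 7$, then $\Mo(d)$ is of general type. If $g=8$, then $\Mo(d)$ is not uniruled.
\end{thm*}

This is Theorem \ref{main}. It applies for instance to quartic threefolds, to intersections of three quadrics and to Gushel-Mukai threefolds. The Abel-Jacobi fibres inherit the same properties (Corollary \ref{AJ}). In genus $7$ the result holds for all $d\geq 5$ (Corollary \ref{seven}). So one rational threefold carries moduli spaces of bundles which are of general type, of every odd dimension. We do not know whether $\Mo(d)$ is of general type for $g=8$, and we do not treat the genera $9$, $10$, $12$.

The proof uses two degenerations, and needs no control of the singularities of $\Mo(d)$. First we specialize $X$ to a singular threefold having a small resolution fibred in quartic del Pezzo surfaces, taken from Takeuchi's list \cite{Take}. By homological projective duality (\cite{Ku1}, \cite{ABB}), a component of the limit of $\Mo(d)$ parametrizes Clifford modules on sections of a ruled surface. Birationally, this is a special subvariety in the sense of Welters \cite{We} and Beauville \cite{Be2}. A similar link between Clifford modules and special subvarieties appears in \cite{Lee}. Then we break the discriminant curve. The special subvariety now maps to two symmetric products of curves, and we bound its ramification from below by adding two log canonical inequalities. The conclusion follows from the semicontinuity of plurigenera, due to Nakayama and Takayama.

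Section \ref{sec:pre} collects the background material. The estimate on symmetric products is proved in Section \ref{sec:sym}, and applied to special subvarieties in Section \ref{sec:special}. In Section \ref{sec:bundles} we go back to vector bundles and prove the theorem.

\section{Preliminaries}\label{sec:pre}

The ground field is $\C$. As in \cite{BF1}, \emph{general} means outside a countable union of proper closed subsets. A variety is of general type, or uniruled, if a smooth projective model of it is. We write $\Spl_Y$ for the algebraic space of simple sheaves on $Y$, see \cite{AK}.

\subsection{The component $\Mo(d)$}

Let $X$ be a general prime Fano threefold of genus $g$, with $3\le g\le 8$. Its lines are parametrized by a smooth irreducible curve. For a rank $2$ sheaf $F$ with $c_1(F)=1$, Riemann-Roch gives:
\begin{equation}\label{chi}
\chi(F,F)=g+3-2c_2(F).
\end{equation}
Set $m_g=\lceil (g+2)/2\rceil$, and let $\Mo(m_g)$ be a component of $\Mo_X(2,1,m_g)$. For $d>m_g$, one defines $\Mo(d)$ as the component of $\Mo_X(2,1,d)$ containing the kernel of a surjection $F\to\OO_L$, where $F\in\Mo(d-1)$ and the line $L\subset X$ are general. It is generically smooth of dimension $2d-g-2$, see \cite[Theorem 3.9 and Definition 3.10]{BF1}.

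The space $\Mo_X(2,1,m_g)$ is described in \cite[Theorem 3.2]{BF2}. It is irreducible for $g\neq4$ (for $g=5$ it is the double cover of the discriminant septic, which is connected by \cite{Be1}). For $g=4$ it consists of two spinor bundles, which are exchanged by monodromy. So the choice of $\Mo(m_g)$ will play no role.

\begin{lem}\label{lines}
Let $E$ be a bundle in $\Mo(m_g)$, and let $L_1,\ldots,L_n$ be disjoint lines such that $E|_{L_i}\cong\OO\oplus\OO(1)$. Then the kernel $F$ of the surjection $E\to\bigoplus_i\OO_{L_i}$ lies in $\Mo(m_g+n)$.
\end{lem}

\begin{proof}
By induction, the kernel $F'$ given by the first $n-1$ lines lies in $\Mo(m_g+n-1)$. It agrees with $E$ near $L_n$, so $\Ext^1(F',\OO_{L_n})=0$. Hence the surjection $F'\to\OO_{L_n}$ extends along any deformation of the pair $(F',L_n)$, and $F$ is a limit of kernels attached to general pairs.
\end{proof}

\subsection{Specialization}

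Consider a projective morphism with connected fibres from a smooth variety onto a smooth curve. The plurigenera of any component of any fibre are at most those of the general fibre, see \cite{Taka} and \cite[Chapter VI]{Nak}. If the general fibre is uniruled, then so are all components of all fibres, see \cite[Section IV.1]{Kol}. We need these facts in the following form.

\begin{lem}\label{special}
Let $\cW$ be an irreducible separated algebraic space of finite type, with a smooth morphism to a smooth variety $T$. If a component of some fibre is of general type (respectively, not uniruled), then so is every component of the general fibre.
\end{lem}

\begin{proof}
The components of the general fibre are conjugate, so it is enough to treat one of them. After an \'etale base change, there is a section meeting the given component. We keep only the components of fibres which meet this section; their union is open. Next we restrict to a smooth curve through the given point and a general point of $T$. A separated algebraic space is a scheme in codimension one, see \cite[Tag 0ADD]{St}. So there is a projective family with smooth total space, which is isomorphic to $\cW$ near the generic point of the given fibre. Now we apply the two facts above.
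\end{proof}

\subsection{Quartic del Pezzo fibrations}\label{dP}

Let $\EE=\bigoplus_i\OO(a_i)$ be a bundle of rank $5$ on $\p^1$, and let $H$ be the tautological class on the bundle of quotients $\p(\EE)$. On any variety over $\p^1$, we write $f$ for the class of a fibre. We consider the complete intersection
\[
Y=Q_1\cap Q_2\subset\p(\EE),\qquad \mbox{with $Q_j\in|2H+k_jf|$ general,}
\]
and its projection $\pi:Y\to\p^1$, for the following values.
\[
\begin{array}{c|c|c|c}
g & (a_i) & (k_1,k_2) & \mbox{number in \cite{Take}}\\ \hline
3 & (0,0,0,0,0) & (1,1) & 2.11.10\\
4 & (0,0,0,0,1) & (1,0) & 2.11.8\\
5 & (0,0,0,1,1) & (0,0) & 2.11.7\\
6 & (0,0,1,1,1) & (0,-1) & 2.11.6\\
7 & (0,1,1,1,1) & (-1,-1) & 2.11.5\\
8 & (0,1,1,1,2) & (-1,-2) & 2.11.4
\end{array}
\]
We have $\deg(\EE)=g-3$ and $k_1+k_2=5-g$, so $-K_Y=H$ and $H^3=2g-2$. By \cite[Theorem 2.11]{Take}, the threefold $Y$ is smooth of Picard number $2$, and its anticanonical contraction $\psi:Y\to X_0$ is small.

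The trivial quotient of $\EE$ of maximal rank defines a subvariety $\p^1\times\Pi$ of $\p(\EE)$, where $\Pi$ is a projective space. The curves contracted by $\psi$ are the sections $\p^1\times\{x\}$, with $x\in\Pi$, which lie in $Y$. We call them \emph{flopping curves}. Intersecting with such a curve and with a line in a fibre, we see that $\Pic(Y)=\Z H\oplus\Z f$.

Thus $X_0$ is a Gorenstein terminal Fano threefold with $\Pic(X_0)=\Z K_{X_0}$. Such a threefold admits a smoothing by \cite{Nam}, and the smoothing preserves the Picard group by \cite{JR}. So $X_0$ is a flat limit of smooth prime Fano threefolds of genus $g$.

Note that in a general fibre of $\pi$ no line meets a flopping curve. Indeed, at most two lines pass through a point of a smooth quartic del Pezzo surface. So such lines would sweep out a divisor of degree $1$ or $2$ on the fibres, whereas $H$ and $f$ have degrees $4$ and $0$.

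\subsection{Clifford modules}\label{cliff}

The pencils of quadrics through the fibres of $\pi$ form the ruled surface $\Sigma=\p(\OO(k_1)\oplus\OO(k_2))$. Let $\Lambda$ be its tautological class. The equations of $Y$ amount to a quadratic form
\[
q\in V_g=\HH^0(\Sigma,\Sym^2\EE\otimes\OO_\Sigma(\Lambda)).
\]
We let $\Delta\subset\Sigma$ be its discriminant curve. A section $C$ of $\Sigma$ defines a quadric bundle $Q_C\subset\p(\EE)$ containing $Y$. Set $\Lambda_n=\Lambda+(n-k_1)f$. Then $Q_2=Q_{C_0}$ for a section $C_0\in|\Lambda_0|$, and for $n\geq0$ we have:
\begin{equation}\label{dim}
\dim|\Lambda_n|=2n+1-(k_1-k_2)=2(m_g+n)-g-2.
\end{equation}

Let $\cB$ be the sheaf of even Clifford algebras of $q$. We will use the following case of homological projective duality, see \cite[Theorems 5.4 and 5.5]{Ku1} and \cite[Theorem 2.19]{ABB}.

\begin{thm}[Kuznetsov, Auel-Bernardara-Bolognesi]\label{HPD}
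There is a fully faithful functor $\ph:\D(\Sigma,\cB)\to\D(Y)$, linear over $\p^1$, whose image consists of the objects $G$ with $\RR\pi_*(G(-H))=0$. Its kernel is the restriction to $Y\times_{\p^1}\Sigma$ of the spinor sheaf of the universal quadric, that is, of the cokernel of Clifford multiplication. The same holds for the fibres over any $t\in\p^1$, compatibly with direct images.
\end{thm}

We recall the local structure of $\cB$, in the \'etale topology. Away from $\Delta$ it is the algebra of $4\times4$ matrices. At a smooth point of $\Delta$, with local equation $\delta$, the quadric is a cone of rank $4$, and $\cB$ is the algebra of $2\times2$ matrices over the order
$\left(\begin{smallmatrix}\OO&\OO\\ \delta\OO&\OO\end{smallmatrix}\right)$.
In the first case there is one indecomposable projective module. In the second there are two, corresponding to the two rulings of the cone. All have rank $4$ over $\OO$.

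The simple module at a point outside $\Delta$ is taken by $\ph$ to a bundle on a fibre $Y_t$, namely the restriction of the spinor bundle of the corresponding quadric. This bundle splits as $\OO\oplus\OO(1)$ on lines. At a smooth point of $\Delta$ a simple module has dimension $2$, and its image is a sheaf of rank $1$ on $Y_t$.

\begin{dfn}
Let $C\in|\Lambda_n|$ be a reduced curve such that $C\cap\Delta$ is finite and reduced. A $\cB$-module is \emph{admissible}, with support $C$, if it is \'etale locally the restriction to $C$ of an indecomposable projective $\cB$-module. Its \emph{type} is the resulting choice of a ruling at each point of $C\cap\Delta$.
\end{dfn}

Assume that $\cS$ is admissible and that its support $C$ is a section. Then the fourfold $Q_C$ is smooth, because its discriminant has simple zeros. The module $\cS$ gives a $4\times4$ matrix factorization of the equation of $Q_C$. The cokernel is a rank $2$ bundle on $Q_C$, globally generated on all fibres, and equal to the spinor bundle on the smooth ones. Its restriction to $Y$ is $\ph(\cS)$.

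\begin{lem}\label{adm}
Let $\cS$ be an admissible module with support $C\in|\Lambda_n|$. Then:
\begin{enumerate}[i)]
\item $\Hom(\cS,\cS)=\C$, $\dim\Ext^1(\cS,\cS)=\dim|\Lambda_n|$ and $\Ext^2(\cS,\cS)=0$;
\item $\cS$ extends to a flat family of admissible modules over an \'etale neighbourhood of $C$ in $|\Lambda_n|$;
\item if $\cS'$ is admissible with support in $|\Lambda_n|$, both supports are smooth and $\chi(\cS')=\chi(\cS)$, then $\cS\cong\cS'$ when the supports and types agree, and $\Hom(\cS,\cS')=0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $C$ is the union of a section and of distinct fibres, so $\HH^1(C,\OO_C)=0$. Locally we have a projective resolution $0\to\cP(-C)\to\cP\to\cS\to0$. Hence the only non-zero local Ext sheaves of $\cS$ are $\OO_C$ in degree $0$ and $\OO_C(C)$ in degree $1$. Since $\HH^1(\Sigma,\OO(\Lambda_n))=0$, we get i).

Along an infinitesimal deformation of $C$, the module $\cS$ extends locally, uniquely up to isomorphism. The obstruction to gluing lies in $\HH^2(C,\OO_C)=0$. So ii) follows by Grothendieck's existence theorem and Artin approximation.

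Two modules with the same support and type differ by a line bundle on $C\cong\p^1$, which is trivial if the Euler characteristics agree. Finally, a non-zero map $\cS\to\cS'$ is injective, since the generic stalk of $\cS$ is simple. So the supports agree, and the map is an isomorphism because $\chi(\cS)=\chi(\cS')$.
\end{proof}

\section{Symmetric products of double covers}\label{sec:sym}

This section contains the main estimate. It does not depend on the previous one.

\subsection{One double cover}

Let $\tilde\Delta\to\p^1$ be a double cover branched at $2\rho>0$ points. We consider the induced finite map of symmetric products:
\[
\nu:Z=\tilde\Delta^{(D)}\longrightarrow(\p^1)^{(D)}=\p^D.
\]
Let $R=K_Z-\nu^*K_{\p^D}$ be its ramification divisor, and let $h$ be the hyperplane class of $\p^D$.

\begin{lem}\label{lc}
In this situation:
\begin{enumerate}[i)]
\item the class $R-\frac{D+\rho}{2}\,\nu^*h$ is nef;
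\item the pair $(Z,R)$ is log canonical;
\item the image in $\p^D$ of any log canonical centre of $(Z,R)$ has the form
\[
\{B+e_1y_1+\cdots+e_my_m \mid y_1,\ldots,y_m\in\p^1\},
\]
where $m\geq0$, $e_i>0$, and $B$ is a fixed effective divisor supported on the branch points.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be the class of the divisor of cycles through a given point, and let $\theta$ be the pull-back to $Z$ of the theta divisor, which is nef. The genus of $\tilde\Delta$ is $\rho-1$, so $K_Z\equiv\theta+(\rho-D-2)x$, see \cite[Chapter VII, \S5]{ACGH}. Since $\nu^*h\equiv2x$, we get $R\equiv\theta+(D+\rho)x$. This is i).

For ii), we have to show that a local generator of $\omega_Z(R)$ has at most simple poles on every birational model. Analytically, $\nu$ is locally a product, with one factor for each point of $\p^1$ in the support of the given divisor. Each factor is a germ of the map $\C^{(e)}\to\C^{(e)}$ induced by $w\mapsto w^2$, taken over $e\cdot[0]$ or over $e\cdot[1]$. So it is enough to treat this map.

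Pull back to $\C^e$, with coordinates $w_1,\ldots,w_e$. Up to constants, the volume forms of the source and of the target become:
\[
\prod_{a<b}(w_a-w_b)\bigwedge_a dw_a \qquad\mbox{and}\qquad \prod_{a<b}(w_a^2-w_b^2)\bigwedge_a w_a\,dw_a.
\]
Thus $R$ has equation $\prod_aw_a\prod_{a<b}(w_a+w_b)$, and the generator of $\omega(R)$ becomes:
\[
\eta=\prod_{a<b}\frac{w_a-w_b}{w_a+w_b}\;\bigwedge_a\frac{dw_a}{w_a}.
\]
For even $e$, Schur's identity \cite{Sch} says:
\[
\prod_{a<b}\frac{w_a-w_b}{w_a+w_b}=\Pf\left(\frac{w_a-w_b}{w_a+w_b}\right)_{a,b}.
\]
For odd $e$ we use it with one more variable, set equal to $0$. Moreover we have:
\[
\frac{w_a-w_b}{w_a+w_b}\,\frac{dw_a}{w_a}\wedge\frac{dw_b}{w_b}=d\log(w_a+w_b)\wedge d\log(w_aw_b).
\]
Expanding the Pfaffian, we write $\eta$ as a linear combination of forms $d\log\varphi_1\wedge\cdots\wedge d\log\varphi_e$. Such forms have at most simple poles on every model, and this property descends along finite maps. This proves ii).

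For iii), take a general point of a log canonical centre, and write its image as $B+\sum e_iy_i$, where the $y_i$ are distinct and are not branch points. The divisor $B$ and the numbers $e_i$ are constant on a dense open subset of the centre, which gives one inclusion. Over a disc around $y_i$ the cover is trivial. Translating in this disc, simultaneously on the two sheets, we get a local flow on $Z$ which lifts a flow on $\p^D$. It preserves $R$, so it preserves each of the finitely many log canonical centres. Hence the $y_i$ can be moved independently, and we get the other inclusion.
\end{proof}

\subsection{Two double covers}\label{two}

Let $\Sigma\to\p^1$ be a geometrically ruled surface, and let $\Delta_+$, $\Delta_-$ be two distinct smooth rational bisections, in the same linear system. Let $\cL$ be a divisor class with $\cL\cdot f=1$, and assume $D=\cL\cdot\Delta_\pm>0$. The class $\cL-\Delta_\pm$ has degree $-1$ on the fibres, so it has no cohomology. Restriction thus gives two isomorphisms:
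\begin{equation}\label{iso}
\Delta_+^{(D)}\cong|\cL|\cong\Delta_-^{(D)}.
\end{equation}

\begin{lem}\label{tangent}
Let $T\subset|\cL|$ be an irreducible subvariety whose general member $C$ is smooth and disjoint from $\Delta_+\cap\Delta_-$. Let $m_\pm$ be the number of distinct points of $C\cap\Delta_\pm$ which move with $C$. Then:
\[
\dim T\le\max(0,\,m_++m_--D).
\]
\end{lem}

\begin{proof}
The tangent space of $T$ at $C$ lies in $\HH^0(C,\cL)\cong\HH^0(\p^1,\OO(D-1))$. Let $y$ be a point of multiplicity $e$ in $C\cap\Delta_\pm$. Differentiating the equation of $C$ restricted to $\Delta_\pm$, we see that a tangent vector vanishes at $y$ to order at least $e-1$, and at least $e$ if $y$ is fixed. This prescribes $2D-m_+-m_-$ zeros on $C$.
\end{proof}

Let now $\cA$ be a class with $\cA\cdot f=1$, and set $\rho=\cA\cdot\Delta_\pm$. Assume $0<\rho<D$, and suppose given a set $S$ of $\rho$ distinct points of $\Delta_+\cap\Delta_-$. We take a general curve $\Delta_0\in|\cA|$, and we consider the double covers
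\begin{equation}\label{covers}
\tilde\Delta_\pm\to\Delta_\pm,\qquad\mbox{branched at the $2\rho$ points of $S\cup(\Delta_0\cap\Delta_\pm)$.}
\end{equation}
By \eqref{iso}, both varieties $Z_\pm=\tilde\Delta_\pm^{(D)}$ are finite covers of $|\cL|\cong\p^D$.

\begin{prop}\label{key}
Let $W$ be a smooth projective variety with a generically finite surjective morphism $w:W\to|\cL|$ which factors through $Z_+$ and through $Z_-$. Then the class
\[
K_W-\left(\frac\rho2-1\right)w^*h
\]
is pseudo-effective. In particular $W$ is of general type if $\rho\ge3$, and is not uniruled if $\rho=2$.
\end{prop}

\begin{proof}
Let $R_W$ be the ramification divisor of $w$, and let $R_\pm$ be the pull-back to $W$ of the ramification divisor of $Z_\pm\to|\cL|$. For $y\in S$, the curves through $y$ form a hyperplane $h_y$ of $|\cL|$. Since $y$ is a branch point, the pull-back of $h_y$ to $Z_+$ is twice an effective divisor. So $\sum_{y\in S}w^*h_y=2G$, with $G$ integral and effective. We claim:
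\begin{equation}\label{ram}
R_W\geq R_++R_--G.
\end{equation}
This is enough. Indeed $K_W=R_W-(D+1)w^*h$. So by \eqref{ram} and Lemma \ref{lc} i), the class $K_W$ is the sum of an effective class, a nef class, and
\[
\left(-(D+1)+(D+\rho)-\frac\rho2\right)w^*h=\left(\frac\rho2-1\right)w^*h.
\]
We prove \eqref{ram} in three steps.

\setcounter{step}{0}
\begin{step}\label{st-general}
{\it No smooth curve $C\in|\cL|$ meets $\Delta_+\cup\Delta_-$ only at points of $\Delta_0$.}

By \eqref{iso} applied to $\cA$, the curve $\Delta_0$ cuts $\rho$ general points on $\Delta_+$. In particular it avoids $\Delta_+\cap\Delta_-$. Consider the smooth curves of $|\cL|$ which avoid $\Delta_+\cap\Delta_-$ and meet $\Delta_\pm$ in exactly $n_\pm$ distinct points, with $1\le n_\pm\le\rho$. By Lemma \ref{tangent} and since $\rho<D$, they form a family of dimension at most $\max(0,n_++n_--D)<n_+$. For each such curve $C$, containing the set $C\cap\Delta_+$ imposes $n_+$ conditions on $\Delta_0$. So a general $\Delta_0$ contains none of these sets.
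\end{step}

\begin{step}
{\it Reduce to a common log canonical centre.}

Let $V$ be a prime divisor of $W$, with multiplicities $r$ in $R_W$ and $r_\pm$ in $R_\pm$. The difference between $K_W$ and the pull-back of the log canonical divisor of the pair on $Z_\pm$ is $R_W-2R_\pm$. So Lemma \ref{lc} ii) gives:
\begin{equation}\label{twice}
r+1\geq2r_+,\qquad r+1\geq2r_-.
\end{equation}
Adding, we get $r\geq r_++r_--1$. Hence \eqref{ram} holds along $V$, unless $V$ is not a component of $G$ and both inequalities \eqref{twice} are equalities. In that case the images of $V$ in $Z_+$ and in $Z_-$ are both log canonical centres.
\end{step}

\begin{step}
{\it Exclude this case.}

Set $T=w(V)$ and $m=\dim T$, so that $m<D$. Let $C$ be general in $T$. By Lemma \ref{lc} iii), each of the sets $C\cap\Delta_\pm$ consists of $m$ points which move independently, and of some fixed branch points. As $V$ is not a component of $G$, the fixed points are not in $S$, so they lie on $\Delta_0$. In particular $C$ avoids $\Delta_+\cap\Delta_-$.

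Suppose that $C$ contains a fibre, and let $y+y'$ be the divisor cut by this fibre on $\Delta_+$. If $y$ moves, then $y'$ is a second moving point, determined by $y$. This contradicts independence. So $y$ and $y'$ lie on $\Delta_0$, which is impossible because $\Delta_0\cap\Delta_+$ consists of general points. Therefore $C$ is a section, hence it is smooth.

Now Lemma \ref{tangent} gives $m\le\max(0,2m-D)$. Since $m<D$, we get $m=0$, and this contradicts Step \ref{st-general}.
\end{step}
This proves \eqref{ram}.
\end{proof}

\section{Special subvarieties of quartic del Pezzo fibrations}\label{sec:special}

We go back to the notation of Section \ref{cliff}. Given $q\in V_g$, consider the smooth curves $C\in|\Lambda_n|$ on which $\det(q)$ has only simple zeros. Let $W_n(q)$ be the variety of pairs formed by such a curve and by the choice of a ruling of the quadric cone at each point of $C\cap\Delta$. It is a finite \'etale cover of an open subset of $|\Lambda_n|$.

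We will determine the birational nature of $W_n(q)$ by specializing $q$. Set:
\[
\rho=2\ \mbox{ for $g=8$},\qquad\rho=3\ \mbox{ for $g=3,5,7$},\qquad\rho=4\ \mbox{ for $g=4,6$}.
\]

\begin{lem}\label{degenerate}
There is a form $q_0\in V_g$ whose discriminant is reduced and contains curves $\Delta_+$, $\Delta_-$, $\Delta_0$ as in Section \ref{two}, with $\Delta_0$ general, such that the rulings of the cones over $\Delta_\pm$ define the double covers \eqref{covers}.
\end{lem}

\begin{proof}
\setcounter{step}{0}
We give explicit equations for $g\geq6$, and then we lower the genus.

\begin{step}
{\it The cases $g=6,7,8$.}

Here $\EE=\OO\oplus\OO(g-6)\oplus\OO(1)^3$. We use coordinates $z,x_0,x_1,x_2,x_3$ of weights $0,g-6,1,1,1$. The coefficient in $q$ of a monomial of weight $a$ is a section of $\Lambda+af$. Choose general sections:
\[
\begin{array}{ll}
u_0 \mbox{ of } \Lambda+(g-6)f, \qquad & u_1\mbox{ of }\Lambda+f,\\
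b_0 \mbox{ of } \Lambda+(g-5)f, & b_1,c,c'\mbox{ of }\cA=\Lambda+2f,
\end{array}
\]
and set:
\[
q_0=2z(u_0x_0+u_1x_1)+2x_2(b_0x_0+b_1x_1)+c\,(x_1^2+x_2^2)+c'x_3^2.
\]
The sections $u_0$ and $u_1$ have no common zero. Indeed, for $g=7$ we have $\Sigma=\p^1\times\p^1$, and they define two horizontal rulings. For $g=6,8$ the surface $\Sigma$ is the blow-up of $\p^2$ at a point, and they define the exceptional curve and a line, in some order.

Since $\HH^1(\Sigma,\OO(f))=0$, the Koszul complex of $(u_0,u_1)$ shows that $b=b_0u_1-b_1u_0$ is a general section of $2\Lambda+(g-4)f$. This is a base point free system of rational bisections: curves of bidegree $(2,1)$ for $g=7$, and plane conics for $g=6,8$. From $\Lambda^2=5-g$ we get:
\[
\cA\cdot(2\Lambda+(g-4)f)=10-g=\rho.
\]

Locally on $\Sigma$, the form $q_0$ is the sum of a hyperbolic plane and of the ternary form obtained by setting $(x_0,x_1)=(u_1y,-u_0y)$, namely:
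\[
c\,u_0^2\,y^2+2b\,yx_2+c\,x_2^2+c'x_3^2.
\]
So the discriminant is the union of the smooth curves:
\[
\Delta_\pm=\{b=\pm u_0c\},\qquad\Delta_0=\{c'=0\}.
\]
On $\Delta_\pm$ the ternary form equals $c\,(x_2\pm u_0y)^2+c'x_3^2$. The cover of rulings is thus obtained by extracting the square root of $-cc'$. It is branched at $\Delta_0\cap\Delta_\pm$ and at the set $S=\{b=c=0\}$, which consists of $\rho$ points of $\Delta_+\cap\Delta_-$.
\end{step}

\begin{step}
{\it Pass from genus $g$ to genus $g-2$, for $g=7,6,5$.}

Let $q_0\in V_g$ be as required, and let $t_0\in\p^1$ be general. The discriminant has five distinct points over $t_0$, so $q_0$ defines a smooth quartic del Pezzo surface over $t_0$.

One of the $16$ lines of this surface is disjoint from $\Pi$. Indeed $\dim\Pi\le2$. A plane cuts the surface in at most four points, or in a line and at most one further point, or in a conic. Each point lies on at most two lines, each line meets five others, and a smooth conic meets eight lines. So at most ten lines meet a given plane.

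A line disjoint from $\Pi$ is a $2$-dimensional quotient of the fibre of $\EE$ at $t_0$, onto which $\OO(1)^{g-3}$ surjects. The kernel $\EE'\subset\EE$ of this quotient is then $\OO^{10-g}\oplus\OO(1)^{g-5}$, which is the bundle attached to genus $g-2$. Since $q_0$ vanishes on the line, $(t-t_0)q_0$ is a section of $\Sym^2\EE'\otimes\OO_\Sigma(\Lambda+f)$. As both $k_j$ increase by $1$ from $g$ to $g-2$, this is an element of $V_{g-2}$, on the same surface $\Sigma$.

The determinant is multiplied by $(t-t_0)^{5-4}$, so the discriminant acquires one reduced fibre. The quadrics away from $t_0$ are unchanged, and so are the covers of $\Delta_\pm$.
\end{step}
This covers all values of $g$.
\end{proof}

\begin{thm}\label{W}
Let $q\in V_g$ be general, and assume $\dim|\Lambda_n|\geq5$. Then every component of $W_n(q)$ is of general type if $g\le7$, and is not uniruled if $g=8$.
\end{thm}

\begin{proof}
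Take $\cL=\Lambda_n$, so that $D=\dim|\Lambda_n|>\rho$, and let $q_0$ be as in Lemma \ref{degenerate}. The variety $W_n(q_0)$ is not empty, since the discriminant is reduced and $|\Lambda_n|$ has no base points. The rulings chosen at the points of $C\cap\Delta_\pm$ define maps $W_n(q_0)\to Z_\pm$ over $|\Lambda_n|$. So Proposition \ref{key} applies to a suitable smooth projective model of any component of $W_n(q_0)$, and the conclusion holds for $q_0$.

As $q$ varies, the $W_n(q)$ form a finite \'etale cover of an open subset of $V_g\times|\Lambda_n|$. Each component of this cover is smooth over $V_g$. It surjects onto that open subset, so it contains a component of $W_n(q_0)$. We conclude by Lemma \ref{special}.
\end{proof}

\section{Vector bundles on prime Fano threefolds}\label{sec:bundles}

In this section $Y$ is a general threefold as in Section \ref{dP}. We carry out on $Y$ the construction of \cite{BF1}, and we identify the resulting component with a component of $W_n(q)$. Then we deform to a prime Fano threefold.

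\subsection{Bundles with minimal $c_2$}

The discriminant of $Q_2=Q_{C_0}$ has degree $2g-6+5k_2$, which is $5,2,4,1,3,0$ for $g=3,\ldots,8$. Its zeros are simple, as one example for each $g$ shows. For $g\le5$ we can take a diagonal form. For $g=6,7,8$, in the coordinates of Lemma \ref{degenerate}, we can take respectively:
\[
zx_1+x_0x_2+tx_3^2,\qquad zx_0+\textstyle\sum_{i=1}^3(t-i)x_i^2,\qquad zx_0+x_1^2+x_2^2+x_3^2.
\]

\begin{lem}\label{minimal}
There is an admissible module $\cS_0$, with support $C_0$, such that the bundle $E=\ph(\cS_0)$ has $c_1(E)=H$ and is trivial on all flopping curves.
\end{lem}

\begin{proof}
The order $\cB|_{C_0}$ is hereditary, and is generically split by Tsen's theorem. So admissible modules on $C_0$ exist. Let $\cS_0$ be one of them, and let $E$ denote the associated bundle on $Q_2$, as well as its restriction to $Y$. We have $c_1(E)=H+\beta f$ for some integer $\beta$, which is the degree of $E$ on each flopping curve.

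Fix a flopping curve $\ell=\p^1\times\{x\}$. Write $\EE=\OO\oplus\EE_1$ accordingly, with coordinate $z$ on the first summand. The equation of $Q_2$ is $z\lambda+q_1$, with $\lambda$ and $q_1$ independent of $z$. The linear form $\lambda$ is non-zero on each fibre, because $\pi$ is smooth along the section $\ell$. The lines in the fibres of $Q_2$ which meet $\ell$ are parametrized by the conic bundle:
\[
P=\{\lambda=q_1=0\}\subset\p(\EE_1).
\]
It has the same discriminant as $Q_2$, so it is a smooth surface. By adjunction:
\[
-K_P=H+(k_1-k_2)f.
\]

This class has positive degree on every section of $P$. This is clear if $k_1>k_2$. If $k_1=k_2$, a section of degree $0$ would give a line through $x$ in
\[
\Pi_2=\{y\in\Pi\mid\p^1\times\{y\}\subset Q_2\}.
\]
But $\Pi_2$ is a point for $g=7$ and a smooth conic for $g=5$. For $g=3$ it is a smooth quartic del Pezzo surface, on which the points $x$ are cut by two further general quadrics, so they lie on no line. Hence all sections of $P$ have self-intersection at least $-1$.

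On each line parametrized by $P$, the bundle $E$ is globally generated of degree $1$. The fibre at $x$ of its subbundle $\OO(1)$ defines a morphism $P\to\p(E|_\ell)$ over $\p^1$. For a smooth quadric this is the usual isomorphism between the conic of lines through $x$ and the projectivized fibre of the spinor bundle. So the morphism is birational, and all sections of $\p(E|_\ell)$ have self-intersection at least $-1$ too. Therefore $E|_\ell$ is trivial if $\beta=0$.

It remains to achieve $\beta=0$. Twisting $\cS_0$ by $f$ changes $\beta$ by $2$. If $g\le7$, then $C_0$ meets $\Delta$. Replacing $\cS_0$ by the kernel of a surjection onto a simple module at a point of $C_0\cap\Delta$ changes $\beta$ by $1$, and we are done. If $g=8$, then $P$ is a constant conic in the variables $x_1,x_2,x_3$. So $\p(E|_\ell)\cong P\cong\p^1\times\p^1$, and $\beta$ is already even.
\end{proof}

\subsection{Adding lines}

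Choose lines $L_1,\ldots,L_n$ in $n$ general fibres of $\pi$. They are disjoint from the flopping curves, and we have:
\[
N_{L_i}\cong\OO\oplus\OO(-1),\qquad E|_{L_i}\cong\OO\oplus\OO(1).
\]
We define a sheaf $F$ on $Y$ by the exact sequence:
\begin{equation}\label{F}
0\to F\to E\to\bigoplus_{i=1}^n\OO_{L_i}\to0.
\end{equation}

\begin{prop}\label{N}
The sheaf $F$ is simple and satisfies $\Ext^2(F,F)=0$. The component $\No$ of $\Spl_Y$ containing $F$ is birational to a component of $W_n(q)$. Moreover, $\No$ has a dense open subvariety $\No^\circ$ such that:
\begin{enumerate}[i)]
\item each $G\in\No^\circ$ is locally free, trivial on the flopping curves, and has $\HH^0(Y,G(-H))=0$;
\item $\Hom(G,G')=0$ for distinct $G,G'\in\No^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be a line in a general fibre $Y_t$. The sheaf $\OO_L(-1)$ has no cohomology, so by Theorem \ref{HPD} the sheaf $\OO_L$ comes from an indecomposable object of $\D(\Sigma_t,\cB|_{\Sigma_t})$. Since $\cB|_{\Sigma_t}$ is hereditary, this object is a shift $\cT[j]$ of an indecomposable module.

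Let $\cS_u$ be the simple module at a general point $u\in\Sigma_t$. Computing on the fibres over $t$, we have:
\[
\RR\Hom(\cS_u,\cT[j])\cong\RR\Hom_{Y_t}(\ph(\cS_u),\OO_L)\cong\RR\Gamma(L,\OO\oplus\OO(-1))\cong\C.
\]
On the other hand, $\RR\Hom(\cS_u,\cT)$ is concentrated in degree $1$, and has dimension $\rk(\cT)/4$. So $j=1$ and $\cT$ has rank $4$. A torsion-free module over $\cB|_{\Sigma_t}$ is locally projective, so the torsion of $\cT$ is a direct summand, and therefore vanishes.

We have thus $\OO_{L_i}=\ph(\cT_i)[1]$, with $\cT_i$ locally projective of rank $4$ on a fibre $f_i$ of $\Sigma$. The sequence \eqref{F} now gives $F=\ph(\cS)$, where $\cS$ is an extension:
\[
0\to\bigoplus_i\cT_i\to\cS\to\cS_0\to0,
\]
whose class in each $\Ext^1(\cS_0,\cT_i)$ is non-zero. This group is the local Ext group at the point $C_0\cap f_i$, which is not on $\Delta$. By Morita equivalence it is identified with the local group $\Ext^1(\OO_{C_0},\OO_{f_i})\cong\C$, and the non-trivial extension is $\OO_{C_0\cup f_i}$. So $\cS$ is admissible, with support $C_0+f_1+\cdots+f_n\in|\Lambda_n|$. By Lemma \ref{adm} i), the sheaf $F$ is simple, $\Ext^2(F,F)=0$, and $\dim\No=\dim|\Lambda_n|$.

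Extend $\cS$ to a family of admissible modules over an irreducible \'etale neighbourhood $U$ of its support. Applying $\ph$ and shrinking $U$, we get a morphism $U\to\No$. It is quasi-finite since $\ph$ is fully faithful, so it is dominant. Taking supports and types, we also get a dominant rational map from $U$ to a component of $W_n(q)$. By Lemma \ref{adm} iii), the two maps have the same fibres on a dense open subset of $U$. So their targets are birational.

Let $\No^\circ$ be a small dense open subvariety of $\No$, consisting of images of modules with smooth support. These images are vector bundles. Triviality on the flopping curves is an open condition which holds for $F$. The vanishing in i) follows from Theorem \ref{HPD}, and ii) follows from Lemma \ref{adm} iii).
\end{proof}

\subsection{The moduli spaces $\Mo(d)$}

We can now prove our main result.

\begin{thm}\label{main}
Let $X$ be a general prime Fano threefold of genus $g$, and assume $2d-g-2\geq5$. Then:
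\begin{enumerate}[A)]
\item if $3\le g\le7$, the variety $\Mo(d)$ is of general type;
\item if $g=8$, the variety $\Mo(d)$ is not uniruled.
\end{enumerate}
\end{thm}

\begin{proof}
We prove part A. The proof of part B is the same, with ``not uniruled'' in place of ``of general type''. Set $n=d-m_g$. By \eqref{dim}, Theorem \ref{W} and Proposition \ref{N}, the variety $\No^\circ$ is of general type.

\setcounter{step}{0}
\begin{step}
{\it Descend to $X_0$.}

The conormal bundle $N_\ell^*$ of a flopping curve $\ell$ in $Y$ is a quotient of its conormal bundle in $\p(\EE)$, which is globally generated. So $\HH^1(\ell,\Sym^jN_\ell^*)=0$ for all $j$. By the theorem on formal functions, a bundle which is trivial on $\ell$ is trivial over a neighbourhood of $\psi(\ell)$.

Hence $F$, $E$ and the bundles of $\No^\circ$ are pulled back from sheaves on $X_0$ which are locally free at the singular points. As $\RR\psi_*\OO_Y=\OO_{X_0}$, pull-back preserves the Ext groups and the deformations of such sheaves. From now on we regard them as sheaves on $X_0$.
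\end{step}

\begin{step}
{\it Deform to a smoothing of $X_0$.}

Let $\cX\to T$ be a projective smoothing of $X_0$, over a smooth pointed curve $(T,0)$. We have $\Ext^2(E,E)=0$ and $\HH^1(L_i,N_{L_i})=0$. So, after an \'etale base change, the sequence \eqref{F} extends to sequences on the nearby fibres $X_t$:
\begin{equation}\label{Ft}
0\to F_t\to E_t\to\bigoplus_i\OO_{L_{i,t}}\to0.
\end{equation}
For $t\neq0$, the bundle $E_t$ has $c_1=1$ and $\HH^0(X_t,E_t(-1))=0$. So $E_t$ and $F_t$ are slope-stable. Moreover $\chi(E_t,E_t)=1-\dim|\Lambda_0|$, so \eqref{chi} and \eqref{dim} give $c_2(E_t)=m_g$. Thus $F_t$ lies in $\Mo_{X_t}(2,1,d)$.

The relative space of simple sheaves of $\cX\to T$ is smooth over $T$ along the open locus where $\Ext^2$ vanishes. Let $\cU$ be the connected component of this locus which contains $F$. It is irreducible and has the section $t\mapsto F_t$. So for general $t$, the stable sheaves of $\cU_t$ form an irreducible open subset of $\Mo_{X_t}(2,1,d)$. Its closure is the unique component $\Mo_t$ containing $F_t$.

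Remove from $\cU$ the complement of $\No^\circ$ in $\cU_0$, and keep only the vector bundles $G$ with $\HH^0(G(-1))=0$. We get an irreducible algebraic space $\cW$ of finite type, smooth over $T$. Its central fibre is $\No^\circ$, its other fibres consist of stable bundles, and its general fibre is dense in $\Mo_t$.

The space $\cW$ is separated. Indeed, if two families over a discrete valuation ring are generically isomorphic, then after rescaling the isomorphism extends to a map which is non-zero on the closed fibre. By stability, or by Proposition \ref{N} ii), this map is an isomorphism. Now Lemma \ref{special} shows that $\Mo_t$ is of general type for general $t\in T$.
\end{step}

\begin{step}
{\it Pass to a general threefold.}

Fix such a value of $t$. The smooth prime Fano threefolds of genus $g$ are parametrized by a smooth irreducible variety. The relative moduli space of stable sheaves is smooth over it at $F_t$. We apply Lemma \ref{special} to the component of the relative smooth locus which contains $F_t$. The sequence \eqref{Ft} deforms to all nearby threefolds, for the same reasons as above. So, on a general $X$, the deformation of $F_t$ is a smooth point of $\Mo_X(2,1,d)$, lying on a component of general type. By Lemma \ref{lines}, this component is $\Mo(d)$.
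\end{step}
The theorem is proved.
\end{proof}

The second Chern class defines the Abel-Jacobi map $\Mo(d)\dashrightarrow J(X)$. Its fibres have dimension at least $2d-g-2-\dim J(X)$, which tends to infinity with $d$.

\begin{corol}\label{AJ}
In the situation of Theorem \ref{main}, the components of a general fibre of the Abel-Jacobi map of $\Mo(d)$ are of general type for $g\le7$, and are not uniruled for $g=8$. In particular, for large $d$ this map is not the maximal rationally connected fibration of $\Mo(d)$.
\end{corol}

\begin{proof}
A subvariety through a general point of a variety of general type is of general type. A variety covered by uniruled subvarieties is uniruled.
\end{proof}

Finally we go back to genus $7$. We write $W^s_{r,c}$ for the Brill-Noether locus of stable bundles on a curve, of rank $r$ and degree $c$, with $h^0\geq s+1$.

\begin{corol}\label{seven}
If $X$ is a general prime Fano threefold of genus $7$, then $\Mo(d)$ is of general type for all $d\geq5$. If $\Gamma$ is a general curve of genus $7$, then for all $r\geq1$ the locus $W^{2r-1}_{r,5r+1}$ on $\Gamma$ has a component of general type, of dimension $2r+1$.
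\end{corol}

\begin{proof}
A general curve $\Gamma$ of genus $7$ is $\Mo(5)$ for a general $X$, see \cite[Section 2.2]{BF1}. By \cite[Theorem 5.11]{BF1}, the space $\Mo(6)$ is isomorphic to $W^1_{1,6}$. This is a proper subvariety of the simple abelian variety $J(\Gamma)$, so it is of general type. For $d\geq7$ we apply Theorem \ref{main}. By \cite[Theorem 5.9]{BF1}, the variety $\Mo(d)$ is then birational to a component of $W^{2r-1}_{r,5r+1}$, with $r=d-5$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[AK]{AK} A. Altman, S. Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980), 50--112.

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[ABB]{ABB} A. Auel, M. Bernardara, M. Bolognesi, \emph{Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems}, J. Math. Pures Appl. 102 (2014), 249--291; arXiv:1109.6938.

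\bibitem[Be1]{Be1} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 309--391.

\bibitem[Be2]{Be2} A. Beauville, \emph{Sous-vari\'et\'es sp\'eciales des vari\'et\'es de Prym}, Compositio Math. 45 (1982), 357--383.

\bibitem[BF1]{BF1} M. C. Brambilla, D. Faenzi, \emph{Vector bundles on Fano threefolds of genus $7$ and Brill-Noether loci}, Internat. J. Math. 25 (2014).

\bibitem[BF2]{BF2} M. C. Brambilla, D. Faenzi, \emph{Moduli spaces of rank $2$ ACM bundles on prime Fano threefolds}, Michigan Math. J. 60 (2011), 113--148; arXiv:0806.2265.

\bibitem[Dr]{Dr} S. Druel, \emph{Espace des modules des faisceaux de rang $2$ semi-stables de classes de Chern $c_1=0$, $c_2=2$ et $c_3=0$ sur la cubique de $\p^4$}, Internat. Math. Res. Notices (2000), 985--1004.

\bibitem[Fa]{Fa} D. Faenzi, \emph{Even and odd instanton bundles on Fano threefolds of Picard number one}, Manuscripta Math. 144 (2014), 199--239.

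\bibitem[IM]{IM} A. Iliev, L. Manivel, \emph{Pfaffian lines and vector bundles on Fano threefolds of genus $8$}, J. Algebraic Geom. 16 (2007), 499--530.

\bibitem[IMa]{IMa} A. Iliev, D. Markushevich, \emph{Parametrization of $\mathrm{Sing}\,\Theta$ for a Fano $3$-fold of genus $7$ by moduli of vector bundles}, Asian J. Math. 11 (2007), 427--458.

\bibitem[JR]{JR} P. Jahnke, I. Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math. Z. 269 (2011), 1129--1136.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ku1]{Ku1} A. Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. 218 (2008), 1340--1369.

\bibitem[Ku2]{Ku2} A. Kuznetsov, \emph{Instanton bundles on Fano threefolds}, Cent. Eur. J. Math. 10 (2012), 1198--1231.

\bibitem[Lee]{Lee} J. C. Lee, \emph{Moduli spaces of modules over even Clifford algebras and Prym varieties}, arXiv:2112.09869.

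\bibitem[LLPZ]{LLPZ} C. Li, Y. Lin, L. Pertusi, X. Zhao, \emph{Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds}, arXiv:2406.09124.

\bibitem[Li]{Li} J. Li, \emph{Kodaira dimension of moduli space of vector bundles on surfaces}, Invent. Math. 115 (1994), 1--40.

\bibitem[Nak]{Nak} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Nam]{Nam} Y. Namikawa, \emph{Smoothing Fano $3$-folds}, J. Algebraic Geom. 6 (1997), 307--324.

\bibitem[Sch]{Sch} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. 139 (1911), 155--250.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Taka]{Taka} S. Takayama, \emph{On the invariance and the lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. 16 (2007), 1--18.

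\bibitem[Take]{Take} K. Takeuchi, \emph{Weak Fano threefolds with del Pezzo fibration}, Eur. J. Math. 8 (2022); arXiv:0910.2188.

\bibitem[We]{We} G. Welters, \emph{Abel-Jacobi isogenies for certain types of Fano threefolds}, Mathematical Centre Tracts 141, Amsterdam, 1981.

\end{thebibliography}

\end{document}
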